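\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\rr}{\mathbf r}
\newcommand{\qq}{\mathfrak q}
\newcommand{\mm}{\mathfrak m}
\newcommand{\LL}{\mathcal L}
\title{Uniqueness of tangent cones\\for three-dimensional area minimizers mod 2}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a three-dimensional area-minimizing flat chain mod $2$ in $\R^n$ has a unique tangent cone at every interior point. There is no restriction on the codimension and no hypothesis on the cone. The main step is a discrete \L{}ojasiewicz inequality, obtained by testing a gluing obstruction for rational necks against an approximate Euler vector field.
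\end{abstract}

\tableofcontents

\section{Introduction}

It is a long-standing question whether an area-minimizing surface has only one tangent cone at each singular point. Positive answers are known in three kinds of situations.
\begin{enumerate}
\item \emph{Dimension two \cite{Morgan,White}.} Here the link of a tangent cone consists of great circles. White proves uniqueness for integral currents by an epiperimetric inequality. Morgan shows that minimizers mod $2$ are immersed surfaces whose sheets cross orthogonally.
\item \emph{Smooth links \cite{AA,Simon83}.} A tangent cone of multiplicity one with smooth embedded link is unique. Allard and Almgren prove this when the Jacobi fields of the link are integrable. Simon removes that hypothesis by means of the \L{}ojasiewicz inequality.
\item \emph{Cylindrical cones \cite{Simon93,Simon94}.} Simon's analysis of cones $C\times\R^k$ gives uniqueness for certain cross-sections $C$. For a $d$-dimensional minimizer mod $2$ it gives uniqueness at $\mathcal H^{d-2}$-almost every point. The corresponding statement for integral currents is proved in \cite{DMS,KW}.
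\end{enumerate}

Further cylinders are treated by Sz\'ekelyhidi \cite{Sze} and by Collins and Li \cite{CL}. The closest work to ours is that of Li \cite{Li}, on special Lagrangian cones in $\C^3$ whose links have transverse double points. Li shows that the logarithmic obstruction to opening these points into necks forces a discrete \L{}ojasiewicz inequality. His theorem assumes that the Jacobi fields are integrable and that the intersection graph is a cactus.

We consider three-dimensional flat chains mod $2$, which are the solutions of the unoriented Plateau problem. The link of a tangent cone is then an immersed minimal surface. It need not be integrable or orientable, and any number of sheets may pass through one point. Such a point can open into a configuration of rational curves with many different scales. Our contribution is a form of the gluing obstruction which applies to all these configurations and survives the failure of integrability.

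\begin{theorem}\label{thm:main}
Let $T$ be a three-dimensional flat chain mod $2$ which minimizes area in an open subset of $\R^n$. Then $T$ has a unique tangent cone at every point of $\operatorname{spt}T\setminus\operatorname{spt}\partial T$. The normalized slice at radius $R$ converges to the link of this cone in the flat norm, at a rate $O(|\log R|^{-\beta})$ for some $\beta>0$.
\end{theorem}

\begin{example}
Let $P_1,\dots,P_Q$ be the coordinate axes in $\C^Q$. The cone $\R\times\bigcup_iP_i$ is minimizing mod $2$, and its link consists of $Q$ great spheres through two antipodal points. The possible necks at these points include the curves $z_i=b_i+\tau_i/(\zeta-\zeta_i)$, $\zeta\in\C\cup\{\infty\}$, their degenerations, and their images under conjugation of some of the coordinates.
\end{example}

The proof also describes the nearby cones.

\begin{theorem}\label{thm:rigidity}
Let $\mathbf C_0$ be a three-dimensional minimizing cone mod $2$. A minimizing cone sufficiently close to $\mathbf C_0$ either has strictly smaller density, or has the same density and a link which is a smooth deformation of the immersed link of $\mathbf C_0$. In particular, the densities of such cones in $\R^n$ form a well-ordered set.
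\end{theorem}

We do not treat integer coefficients, for which links can have branch points and multiplicity, and necks can have positive genus.

\subsection{The main estimates}

Fix a minimizing cone $\mathbf C_0$ with link $\Lambda$, and put
\[
m(R)=R^{-3}\|T\|(B_R)-\|\mathbf C_0\|(B_1),\qquad E(R)=m(2R)-m(R/2).
\]
We show that, for some $q\in(1,2)$,
\begin{equation}\label{eq:loj}
m(R)^q\le E(R)
\end{equation}
whenever $m(R)\ge0$ and $T$ is close to $\mathbf C_0$ at scale $R$. As in \cite{Li}, the condition $q<2$ makes $\sqrt E$ summable over scales, and uniqueness follows.

\subsection{Proof sketch for the discrete \L{}ojasiewicz estimate}

Suppose first that $\Lambda$ has one double point. A slice of $T$ is close to a member $F_s$ of a finite-dimensional analytic family of immersions, with the double point replaced by a neck $xy=c$. Let $d(s)$ be the separation of the two sheets, and let $\alpha(s)$ measure their failure to be complex for a common complex structure. Up to a quadratic form in the small quantities, the area excess is
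\[
\mathcal W=A(s)-8\pi\Ree(c\,\alpha(s))-2\pi|c|^2\log\frac1{|c|}+\frac{\pi|d(s)|^2}{\log(1/|c|)},
\]
where $A(s)=\Area(F_s)-\Area(\Lambda)$. In the integrable case $A=0$, and the logarithmic terms obstruct the gluing at leading order. In general $A$ may cancel them.

\paragraph{The gluing obstruction.}
Let $\Psi$ be the sum of the first two terms. Suppose that $c$ and $d$ have size at most $t$, and that $\Psi$ has size at most $t^2$. These three functions are analytic. Curve selection gives a vector $\xi$ of length at most $t^\delta$ along which, up to smaller powers of $t$, they are homogeneous of degrees $1$, $1$ and $2$. Only the logarithms fail to be homogeneous, so
\[
\xi\mathcal W\approx2\mathcal W+2\pi|c|^2+\frac{\pi|d|^2}{\log^2(1/|c|)}.
\]
Both new terms are positive, and $\mathcal W\approx3m$ is nonnegative. The slice is almost stationary, so the left side is at most about $t^\delta\sqrt E$. The gain of $t^\delta$ gives $q<2$.

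With more sheets, we show that the necks have genus zero. Their scales form a tree, and each edge of the tree contributes positive terms of the same two kinds.

\paragraph{Sources of the method.}
The passage from a logarithmic gluing obstruction to \eqref{eq:loj} is the idea of \cite{Li}. \L{}ojasiewicz inequalities near bubbling configurations also appear in \cite{MRS}. Our use of curve selection is in the spirit of \cite{KMP}. The sign of the $|c|^2$ term reflects the positive isotropic curvature of the sphere, as in \cite{MM}.

\section{Background}

\subsection{The monotonicity formula and the boundary formula}

We use the standard theory of minimizers mod $2$ \cite{Allard,Federer}. They are stationary varifolds of multiplicity one. A sequence with locally bounded mass subconverges to a minimizer, both as chains and as varifolds, and smoothly near regular points of the limit. If $\R\times S$ is minimizing, so is $S$.

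\begin{notation}
Write $T_{0,R}$ for the dilation of $T$ by $1/R$, and $\Gamma_R$ for the boundary of its restriction to $B_1$. The flat norm is $\mathbf F$, and $x^\perp$ is the normal part of the position vector.
\end{notation}

For $R_1<R_2$ and almost every $R$,
\begin{equation}\label{eq:mono}
m(R_2)-m(R_1)=\int_{B_{R_2}\setminus B_{R_1}}\frac{|x^\perp|^2}{|x|^5}\,d\|T\|,\qquad
3\|T_{0,R}\|(B_1)=\int_{\Gamma_R}\sqrt{1-|x^\perp|^2}.
\end{equation}
Radial projection of $T$ to the sphere has Jacobian $|x^\perp||x|^{-4}$. Hence
\begin{equation}\label{eq:drift}
\mathbf F(\Gamma_R-\Gamma_{R'})\le C\sqrt{E(R)},\qquad R/2\le R'\le2R.
\end{equation}

\subsection{Classification of transverse limits}

By Morgan's theorem \cite{Morgan}, a two-dimensional minimizing cone mod $2$ is a union of mutually orthogonal planes. Suppose that all rescalings of a surface about a point $q$, over some range of scales, are smoothly close to such cones with $Q$ planes. The corresponding region then consists of $Q$ annuli, each nearly flat at every scale. We call them \emph{cylinders about $q$}.

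Apply this at a point of a two-dimensional minimizer, or of the link of a three-dimensional minimizing cone. The closure of each cylinder is stationary and has density one at the point, so it is smooth by Allard's theorem. Both kinds of surfaces are therefore immersed, with isolated multiple points at which the sheets are mutually orthogonal.

The next lemma uses Morgan's projection argument. See \cite{EFM} for related results with integer coefficients.

\begin{lemma}\label{lem:entire}
Let $S$ be an entire two-dimensional minimizer mod $2$ with finite density $Q$ at infinity. Then $S$ has $Q$ ends, and each of its immersed components is embedded and has genus zero. The incidence graph of components and multiple points is a forest.
\end{lemma}

\begin{proof}
Outside a compact set, $S$ consists of $Q$ cylinders. Each is conformally $\{|\zeta|>1\}$, and its harmonic position vector has size $|\zeta|^{1+o(1)}$. It therefore has the form
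\[
\Ree(A_i\zeta)+b_i\log|\zeta|+\text{const}+O(|\zeta|^{-1}).
\]
The planes $P_i$ spanned by $\Ree A_i$ and $\operatorname{Im}A_i$ form the tangent cone at infinity, so they are mutually orthogonal. Let $\pi_i$ be the projection to $P_i$.

Cut each end at $|\zeta|=R$, obtaining curves $\gamma_i$ which bound a compact part $S_R$. Let $\mathfrak a_i$ be the area enclosed by $\pi_i(\gamma_i)$. The components of $\gamma_i$ orthogonal to $P_i$ oscillate by $O(R^{-1})$. Spanning each $\gamma_i$ by a graph gives $\Area(S_R)\le\sum_i\mathfrak a_i+O(R^{-2})$. For $l\ne i$, the curve $\pi_i(\gamma_l)$ has length $O(R^{-1})$. So the points of $P_i$ with an odd number of preimages in $S_R$ have area at least $\mathfrak a_i-O(R^{-2})$. On the other hand,
\[
\sum_i|\operatorname{Jac}\pi_i|\le\tfrac12\sum_i|d\pi_i|^2\le1\quad\text{on }S.
\]
Letting $R\to\infty$, we find equality here, and almost every point of $P_i$ has at most one preimage.

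Thus $S$ is tangent to $\bigoplus_iP_i$ and each $\pi_i$ is weakly conformal and harmonic. On a component it is constant or open, and in the second case it is injective. Every component has an end, so it embeds in a plane. On an end $l\ne i$, the map $\pi_i$ is holomorphic or antiholomorphic with at most logarithmic growth, hence bounded. So $\pi_i$ is constant on components which do not contain the $i$th end.

Distinct components therefore lie in translates of mutually orthogonal subspaces. A cycle in the incidence graph would give nonzero mutually orthogonal vectors with sum zero.
\end{proof}

\subsection{Deformations of the link}\label{sect:LS}

Let $F:\Sigma\to S^{n-1}$ parametrize $\Lambda$, and let $\mathcal P\subset\Sigma$ be the finite set of preimages of multiple points. Let $\mathcal M$ be the Euler--Lagrange operator of area for normal graphs over $F$, let $\mathcal J$ be its linearization, and put $K=\ker\mathcal J$. Fix a smooth function $\chi\ge0$ which vanishes near $\mathcal P$ and is not identically zero on any component.

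By unique continuation, $\int\chi\langle\cdot,\cdot\rangle$ is an inner product on $K$. Consequently, for a smooth section $G$,
\begin{equation}\label{eq:kernel}
\mathcal JG\in\chi K,\quad G\perp\chi K\qquad\Longrightarrow\qquad G=0.
\end{equation}
The analytic implicit function theorem gives sections $G_s$, for $s$ near $0$ in $K^*$, with
\[
\mathcal M(G_s)=\chi\,\mu(s),\qquad \mu(s)\in K,\qquad \int\chi\langle G_s,\cdot\rangle=s\ \text{ on }K.
\]
The function $\mu$ and the area of the graph of $G_s$ are analytic in $s$.

Near $\mathcal P$ these graphs are minimal, and are jointly analytic in $s$ and the space variable \cite{Morrey}. Isothermal coordinates for analytic metrics depend analytically on parameters. After composing with diffeomorphisms of $\Sigma$, we may therefore parametrize the graphs by maps $F_s$ with the following property. Around each $i\in\mathcal P$ there is a fixed disk $\{|z|<4\}$, disjoint from the other disks and from $\operatorname{spt}\chi$, on which $F_s=u_i(s,z)$ is conformal and analytic in $(s,z)$. In particular,
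\[
\Delta u_i=-|\nabla u_i|^2u_i.
\]
The mean curvature $H_s$ of $F_s$ in the sphere is linear in $\mu(s)$, with coefficients smooth in $s$. We usually omit $s$ from $u_i$.

\subsection{A linear gradient estimate}

\begin{lemma}\label{lem:gradient}
Let $N$ be a compact surface of bounded geometry, with a collar $N'$ of definite width around $\partial N$. Then
\[
\sup_N|\nabla w|\le C\Bigl(\|\Delta w\|_{L^1}+\sup_N|\Delta w|+\sup_{N'}|\nabla w|\Bigr).
\]
The constant depends on the geometry bounds and the length of $\partial N$, but not on the diameter of $N$.
\end{lemma}

\begin{proof}
Let $B$ denote the bracket. Testing with a truncation of $w$ gives $\int_{\{a<w<b\}}|\nabla w|^2\le C(b-a)B$. Suppose the maximum $M$ of $|\nabla w|$ is attained outside $N'$. On a ball of fixed radius about this point, $w$ oscillates by at most $CM$, so its energy there is at most $CMB$. The interior estimate gives $M\le C(\sqrt{MB}+B)$.
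\end{proof}

\subsection{Approximate Euler vector fields}

We use the structure $\R_{\mathrm{an}}^{\R}$, generated by restricted analytic functions and real powers. It is o-minimal and polynomially bounded \cite{Miller}. Thus definable choice holds, definable functions of one variable are $C^1$ and monotone near $0^+$, and a positive one is bounded below there by a power \cite{DM}.

\begin{lemma}\label{lem:euler}
Let $g_1,\dots,g_r$ be definable $C^1$ functions on an open set $\mathcal U\subset\R^d$. Let $p_k\in\mathcal U$, $t_k\downarrow0$ and $b_a\in\R$ satisfy $|g_a(p_k)|\le t_k^{b_a-o(1)}$. Then there are $\delta>0$ and vectors $\xi_k$ such that, for large $k$,
\[
|dg_a(p_k)[\xi_k]-b_ag_a(p_k)|\le t_k^{b_a+\delta},\qquad a=1,\dots,r.
\]
\end{lemma}

\begin{proof}
Consider the definable function
\[
D(t,\tau)=\sup_p\ \inf_\xi\ \max_a\ t^{-b_a}|dg_a(p)[\xi]-b_ag_a(p)|,
\]
where $p$ ranges over the points with $|g_a(p)|\le t^{b_a}/\tau$ for all $a$, and $\sup\emptyset=0$. We claim that $D(t,\tau)\to0$ as $t\to0$, for fixed $\tau$. Otherwise there is a definable curve $p(t)$ along which the infimum stays above a positive constant. The functions $h_a(t)=t^{-b_a}g_a(p(t))$ are bounded and definable, so $th_a'(t)\to0$. The choice $\xi=tp'(t)$ is then a contradiction.

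Let $t_*(\tau)>0$ be the supremum of the $t_0\le1$ such that $D(t,\tau)\le\tau$ for all $t\le t_0$. This function is definable, so $t_*(\tau)\ge\tau^C$ for small $\tau$. Take $\tau=t_k^{1/(2C)}$.
\end{proof}

\section{Neck extraction}\label{sect:necks}

In this section and the next, $T=T_k$ is a sequence of minimizers without boundary in $B_4$, converging to $\mathbf C_0$, with $m(1)\ge0$. Put $E=E(1)$. We suppress $k$ and pass to subsequences freely. The notation $A\lesssim B$ means $A\le CB$ with $C$ independent of $k$.

\subsection{Choice of a slice}

Apply the Hardy--Littlewood maximal inequality to the radial distribution of the first integrand in \eqref{eq:mono}. This gives a radius $R\in(1,3/2)$ such that, after rescaling $R$ to $1$, the slice $\Gamma$ satisfies the second identity in \eqref{eq:mono} and
\begin{equation}\label{eq:good}
\int_\Gamma|x^\perp|^2\lesssim E,\qquad \int_{\{||x|-1|<r\}}|x^\perp|^2\,d\|T\|\lesssim rE\quad(r<1/4).
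\end{equation}
Write $m=m(R)\ge m(1)$.

Over compact subsets of $\Sigma\setminus\mathcal P$, the slice is the graph of a section $G$ tending smoothly to zero. Choose $s$ so that $G-G_s\perp\chi K$. Parametrize the graph by a map $\tilde u$, using the same diffeomorphism as for $F_s$. This also transfers the coordinates $z$ to $\Gamma$. Let $\eta$ be the $C^3$ norm of $\tilde u-F_s$ outside the disks $\{|z|<1/2\}$, and set
\[
t=\max\{\eta,\sqrt m\},\qquad L=\log(1/t).
\]
Our aim is to derive a contradiction from the assumption
\begin{equation}\label{eq:hyp}
t>0,\qquad \sqrt E\le t^{2-o(1)}.
\end{equation}

\begin{notation}
A quantity is $O(t^{b-})$ if it is at most $t^{b-o(1)}$. It is $O(t^{b+})$ if it is at most $t^{b+\delta}$ for some $\delta>0$ independent of $k$. We resolve the slice down to the scale
\[
\sigma=L\max\{t^2,\sqrt E\}=O(t^{2-}).
\]
\end{notation}

\subsection{Decomposition into cylinders and bounded pieces}

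\begin{proposition}\label{prop:slice}
There are a smooth closed immersed surface $S$ in $S^{n-1}$ and a function $\rr$ on $S$, with $\sigma\lesssim\rr\lesssim1$, such that:
\begin{enumerate}
\item $S=\Gamma$ outside boundedly many disjoint balls of radius $O(\sigma)$, and
\begin{equation}\label{eq:areaS}
\Area(S)=\Area(\Lambda)+3m+O(\sigma^2).
\end{equation}
\item The metric $\hat g=\rr^{-2}g_S$ has bounded geometry. The surface is a union of boundedly many pieces of bounded $\hat g$-diameter and boundedly many cylinders of length $O(L)$. On a cylinder about $q$, the function $\rr$ is comparable to $|x-q|$.
\item The part of $S$ enclosed by the curves $\{|z|=3\}$ is a union of planar domains.
\item The mean curvature of $S$ in the sphere satisfies $\rr^2|H|\lesssim\sigma$. Over compact subsets of $\Sigma\setminus\mathcal P$, it is $O(\sigma)$ in every $C^l$ norm.
\end{enumerate}
\end{proposition}

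\begin{proof}
\emph{Step 1: limits at small scales.}
Let $q\in S^{n-1}$ and $\sigma\lesssim r\to0$. By \eqref{eq:good},
\[
r^{-3}\int_{B_{Cr}(q)}|x^\perp|^2\,d\|T\|\lesssim E/r^2\to0.
\]
Hence $(T-q)/r$ subconverges to a product $\R\times S'$, where $S'$ is an entire minimizer of finite density. Away from its multiple points, $S'$ is the smooth limit of $(\Gamma-q)/r$. We call it the limit at $(q,r)$.

\smallskip\noindent\emph{Step 2: induction on the number of sheets.}
Suppose that $r\gg\sigma$ and that the limit at $(q,r)$ is a cone with $Q\ge2$ planes. We modify $\Gamma\cap B_r(q)$ into a union of planar domains, with $Q$ boundary circles in all.

Let $\Theta(y,\rho)$ be the normalized density ratio of $T$. Let $r'$ be the least $\rho\ge\sigma$ such that $\Theta(y,\rho)\ge Q-\frac12$ for some $y\in S^{n-1}\cap\overline B_{r/2}(q)$, and let $q'$ be such a point. Then $r'$ and $|q'-q|$ are $o(r)$. Monotonicity gives
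\[
Q-\tfrac12\le\Theta(q',\rho)\le Q+o(1),\qquad r'\le\rho\le r.
\]
The densities of the limits at points and at infinity are integers. So every limit at $(q',\rho)$ with $r'\ll\rho\le r$ is a cone with $Q$ planes. Therefore $\Gamma$ consists of $Q$ cylinders about $q'$ between the radii $Cr'$ and $r$, for some fixed $C$.

If $r'\lesssim\sigma$, discard the part of $\Gamma$ in $B_{Cr'}(q')$ and close each cylinder by a nearly flat disk. Otherwise the limit $S'$ at $(q',r')$ has $Q$ ends. It has no point of density $Q$, by the minimality of $r'$. Apply the induction hypothesis at each multiple point of $S'$, at a radius $r''$ with $r''/r'\to0$ so slowly that the intervening region consists of cylinders. By Lemma~\ref{lem:entire}, we are gluing planar domains according to a forest. The result is again planar.

Start the construction in the same way at each multiple point of $\Lambda$. Take $\rr$ comparable to the distance from the centre on each cylinder, and to the relevant scale on each remaining piece. This proves (2), (3) and the first part of (1).

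\smallskip\noindent\emph{Step 3: mean curvature.}
On the added disks, $\rr$ is comparable to $\sigma$ and $|H|\lesssim\sigma^{-1}$. At other points, the sheet of $T$ has bounded geometry at scale $\rr$, and $x^\perp$ is a Jacobi field on it. By \eqref{eq:good} and interior estimates,
\[
|\nabla^lx^\perp|\lesssim\sqrt E\,\rr^{-1-l}.
\]
Let $\mathrm{II}$ be the second fundamental form of $T$, and let $e$ be the unit vector along the tangential part $x^\top$. Minimality of $T$ gives $|H|\lesssim|\mathrm{II}(e,e)|+|x^\perp|$, and $\mathrm{II}(x^\top,\cdot)=-\nabla^\perp x^\perp$. These relations and their derivatives prove (4).

\smallskip\noindent\emph{Step 4: area.}
Let $a$ be the area of the discarded part of $\Gamma$. Then $\Area(\Gamma)=\Area(S)+a+O(\sigma^2)$, while \eqref{eq:mono} and \eqref{eq:good} give
\[
\Area(\Gamma)=\Area(\Lambda)+3m+O(E).
\]
The cycle $\Gamma-S$ bounds a chain of mass $O(\sigma(a+\sigma^2))$, by coning in each small ball. Adding the cone over $S$ gives a competitor for $T$ in $B_1$, so
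\[
\Area(\Lambda)+3m\le\Area(S)+C\sigma(a+\sigma^2).
\]
Hence $a\lesssim\sigma^2$, and \eqref{eq:areaS} follows.
\end{proof}

\subsection{Conformal coordinates on the necks}

Fix one of the planar domains in Proposition~\ref{prop:slice}. Its boundary circles correspond to a subset $I\subset\mathcal P$, whose elements we call \emph{ends}. Orient the domain, and replace $z$ by $\bar z$ at some ends so that the orientations agree.

On $\{1/2\le|z|\le3\}$, the Beltrami coefficient of $S$ in the coordinate $z$ is $O(\eta)$ in $C^2$. Cut it off between $|z|=2$ and $|z|=3$, and attach the disk $\{|z|\ge3\}\cup\{\infty\}$ at each end. We obtain a Riemann sphere. Let $z_i$ be the global holomorphic coordinate on it with $z_i=z+O(1/z)$ at the point $\infty$ of the $i$th disk.

On compact subsets of $\{z\ne0\}$, the dilatation of $z\mapsto z_i$ tends to zero. Any limit is a normalized univalent function on the sphere minus a point, so $z_i\to z$. Put
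\[
\vartheta=\max_i\sup_{|z|\ge1/2}|z_i-z|.
\]
Elliptic estimates bound $z_i-z$ in $C^2(\{3/4\le|z|\le2\})$ by $C(\eta+\vartheta)$.

For $i\ne j$, let $a_{ij}$ be the value of $z_i$ at the pole of $z_j$. The coordinates are related by M\"obius maps, so
\begin{equation}\label{eq:conic}
x_{ij}x_{ji}=c_{ij}=c_{ji}\ne0,\qquad x_{ij}:=z_i-a_{ij}.
\end{equation}
Since $z_i\to z$, the other ends shrink to $0$ in the coordinate $z_i$. Thus $a_{ij}\to0$ and $c_{ij}\to0$. The \emph{neck} is
\[
N=\{|z_i|<1\text{ for all }i\in I\}\subset S.
\]
A neck with only one end is a disk. Maxima and sums over necks are understood below.

Let $u$ denote the immersion of $S$. We identify the complement of the necks with $\Sigma^0=\Sigma\setminus\bigcup\{|z|<1\}$, by the coordinate $z_i$ near the $i$th circle and by $\tilde u$ for $|z|\ge2$, interpolating between them. Write
\[
u=F_s+v\ \text{ on }\Sigma^0,\qquad u=\sum_{i\in I}u_i(z_i)+W\ \text{ on }N.
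\]
Then $\|v\|_{C^2}\lesssim\eta+\vartheta$. On $N$ define
\[
w_i=u-u_i(z_i),\qquad w_{ij}=u_j(z_j)-u_j(a_{ji}),\qquad d_i=\sum_{j\ne i}u_j(a_{ji}).
\]
Thus
\begin{equation}\label{eq:wi}
w_i=\sum_{j\ne i}w_{ij}+W+d_i,\qquad |w_{ij}|\lesssim|x_{ji}|.
\end{equation}
Derivatives on $N$ are measured in $\hat g$. We put
\[
V_i=|\nabla u_i|^2,\qquad c=\max|c_{ij}|,\qquad M=\sup|\nabla W|.
\]

The functions $\log|x_{ij}|$ are harmonic, with bounded gradient on the collars of $\partial N$. Lemma~\ref{lem:gradient} and $\operatorname{diam}N\lesssim L$ give
\begin{equation}\label{eq:logx}
|dz_i|\lesssim|x_{ij}|,\qquad |c_{ij}|\ge t^C.
\end{equation}
Let $\operatorname{dist}_i$ be the distance from the circle $\{|z_i|=1\}$. Since $N$ is planar, each cylinder separates it. A point with $\operatorname{dist}_i=r$ is therefore separated from that circle by annuli of total modulus at least $r/C-C$. The function $z_i$ is univalent, so the Gr\"otzsch inequality and Cauchy's estimate give, for some $\kappa>0$,
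\begin{equation}\label{eq:decay}
|dz_i|\lesssim e^{-\kappa\operatorname{dist}_i}.
\end{equation}

\subsection{Estimates on the necks}

The immersion satisfies $\Delta u=-|\nabla u|^2u+\rr^2H$ on $N$. Hence
\[
\Delta W=-\sum_iV_iw_i-\Bigl(2\sum_{i<j}\nabla u_i\cdot\nabla u_j+2\sum_i\nabla u_i\cdot\nabla W+|\nabla W|^2\Bigr)u+\rr^2H.
\]
The first term in the bracket does not decay along the cylinders. To remove it, put
\[
P=\sum_{i<j}w_{ij}\cdot w_{ji},\qquad W'=W+Pu.
\]
By \eqref{eq:conic} and \eqref{eq:logx}, $|P|+|\nabla P|\lesssim c$ and $V_i|w_{ij}|\lesssim c|dz_i|$. Also
\[
\Delta P=2\sum_{i<j}\nabla u_i\cdot\nabla u_j-\sum_{i\ne j}V_i\,u_i\cdot w_{ij}.
\]
Using $|\nabla W|\lesssim\rr+\sum_i|dz_i|$ on the quadratic term, we obtain
\begin{equation}\label{eq:Wprime}
|\Delta W'|\lesssim\Bigl(\rr+\sum_i|dz_i|\Bigr)(c+|\nabla W|)+\sum_i|dz_i|^2|W+d_i|+\sigma.
\end{equation}

Set $Z=\eta+\vartheta+c+M$ and $N_\tau=\bigcup_i\{\tau<|z_i|\le1\}$. Since $w_i=v$ on the $i$th circle, \eqref{eq:wi} gives $|W+d_i|\lesssim Z(1+\operatorname{dist}_i)$. Outside $N_\tau$, for large $k$, we have $\rr\lesssim\tau$, and the integral of $\rr$ is a geometric sum along each cylinder. Together with \eqref{eq:decay}, this gives
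\begin{equation}\label{eq:tight}
\int_{N\setminus N_\tau}|\Delta W'|+\sup_{N\setminus N_\tau}|\Delta W'|\le\epsilon(\tau)Z+C\sigma L
\end{equation}
for large $k$, where $\epsilon(\tau)\to0$ as $\tau\to0$.

\begin{proposition}\label{prop:linear}
\begin{enumerate}
\item We have $Z\lesssim\eta+\sigma L\lesssim t$.
\item If $c+\sigma L=o(\eta)$, there are an end $i$ and $\kappa>0$ such that, for each small $\tau$ and all large $k$,
\[
\Bigl|\int_{|z_i|=\tau}\partial_\nu W\Bigr|\ge\kappa\eta.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: pass to a linear limit.}
Suppose $\sigma L=o(Z)$. The maps $u$ and $u_i$ are conformal, and harmonic up to an error $O(\sigma)$. By interior estimates, $w_i/Z$ converges smoothly on compact subsets of $\{0<|z_i|<3/2\}$. By \eqref{eq:wi}, the limit is
\begin{equation}\label{eq:limit}
\hat w_i=2\Ree\Bigl(z^{-1}\sum_{j\ne i}\hat c_{ij}\,\partial u_j(0)\Bigr)+\hat W_i,\qquad |\nabla\hat W_i|_{\mathrm{Eucl}}\lesssim|z|^{-1}.
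\end{equation}
Here $\hat c_{ij}=\lim c_{ij}/Z$, and the sheets $u_j$ are taken at $s=0$. Likewise $(G-G_s)/Z$ converges smoothly on compact subsets of $\Sigma\setminus\mathcal P$. Its limit $\hat G$ satisfies $\mathcal J\hat G\in\chi K$ and $\hat G\perp\chi K$. On the $i$th disk, $\hat G$ is the normal part of $\hat w_i$.

\smallskip\noindent\emph{Step 2: prove (1).}
Suppose that also $\eta=o(Z)$. Then $\hat G$ vanishes outside the disks $\{|z|<1/2\}$, and hence everywhere by unique continuation. The tangent planes of the sheets are mutually orthogonal, so \eqref{eq:limit} forces $\hat c_{ij}=0$.

Thus $\hat w_i=du_i(X)$ is tangential. The linearized conformality condition says that $X$ is holomorphic. It has at most logarithmic growth, so it extends across $0$. Near $|z|=1/2$ and up to $|z|=1$, we have $w_i=u_i(z)-u_i(z_i)+O(\eta)$. Hence $X=-\lim(z_i-z)/Z$ there. This limit is holomorphic on $\{|z|>1/2\}$ and vanishes at infinity. Therefore $X=0$, $\hat W_i=0$ and $\vartheta=o(Z)$.

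By \eqref{eq:Wprime} and \eqref{eq:decay}, $\Delta W'=o(Z)$ on each fixed $N_\tau$. Now \eqref{eq:tight} and Lemma~\ref{lem:gradient} give $\sup|\nabla W'|=o(Z)$, so $M=o(Z)$. All four terms of $Z$ are $o(Z)$, which is absurd.

\smallskip\noindent\emph{Step 3: prove (2).}
Here $Z$ is comparable to $\eta$, so $\hat G\ne0$, and $\hat c_{ij}=0$. Near each puncture, the Jacobi field $\hat G$ has the form $b_i\log|z|+O(1)$. If all $b_i$ vanished, it would extend smoothly, contrary to \eqref{eq:kernel}. For an end with $b_i\ne0$, the normal part of the flux of $\hat W_i$ through $|z|=\tau$ tends to $2\pi b_i$ as $\tau\to0$.
\end{proof}

Choose an end in each neck, label it $1$, and put $W^\circ=W+d_1$. Since $\operatorname{diam}N\lesssim L$, the proposition gives
\begin{equation}\label{eq:sizes}
c+M+\|v\|_{C^2}+|\mu(s)|\lesssim t,\qquad |W^\circ|+|d_i-d_1|\lesssim tL.
\end{equation}
The bound for $\mu$ follows from $\mathcal M(G_s)=\mathcal M(G)+O(\eta)$ on $\operatorname{spt}\chi$.

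\subsection{The area formula}

The neck with $z=z_1$ is determined by the free parameters
\[
a_j=a_{1j},\qquad a_{j1},\qquad c_j=c_{1j}\qquad(j\ne1),
\]
through $z_j=a_{j1}+c_j/(z-a_j)$. All $a_{ij}$ and $c_{ij}$ are rational functions of these. Let $p$ denote the collection of $s$ and the parameters of all necks.

We now allow $p$, $v$ and $W$ to vary, subject only to the matching condition $v=w_i$ on each boundary circle. The resulting map $u$ takes values in $\R^n$. Define
\[
\LL=\Area(u|_{\Sigma^0})+\frac12\int_N|\nabla u|^2-\frac12\int(|u|^2-1)\,d\mathsf V,
\]
where $\mathsf V$ is twice the area measure of $F_s$ on $\Sigma^0$, and has density $\sum_iV_i$ on $N$. At the actual surface, $\LL=\Area(S)$.

Let $R_{ij}$ be $w_{ij}$ minus its linear Taylor term in $x_{ji}$. Using the complex bilinear product on $\C^n$, put
\begin{gather*}
\Psi(p)=\Area(F_s)-\Area(\Lambda)-8\pi\sum_{i<j}\Ree\bigl(c_{ij}\,\partial u_i(a_{ij})\cdot\partial u_j(a_{ji})\bigr),\\
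\qq=-\frac12\sum_iV_i|w_i|^2-\sum_{i<j}V_i\,u_i\cdot R_{ij}.
\end{gather*}
A \emph{quadratic remainder} is a smooth function of the variables $(s,a_{ij})$ and
\[
y=(c_{ij},\ d_i-d_1,\ \mu,\ v,\ W^\circ|_{\partial N}),
\]
regarded as independent, which vanishes to second order at $y=0$. The last two entries of $y$ are measured in $C^1$ and $C^0$.

\begin{proposition}\label{prop:area}
There is a quadratic remainder $\mathcal S$ such that
\begin{equation}\label{eq:area}
\LL=\Area(\Lambda)+\Psi(p)+\int_N\Bigl(\qq+\frac12|\nabla W|^2\Bigr)+\mathcal S.
\end{equation}
In particular, $\Psi=O(t^{2-})$ at the actual surface.
\end{proposition}

\begin{proof}
We write $\equiv$ for equality up to quadratic remainders, and $\partial_iN$ for the $i$th circle.

\smallskip\noindent\emph{Step 1: expand the two parts.}
On $\Sigma^0$, Taylor expansion in $v$ gives
\[
\Area(F_s|_{\Sigma^0})-\int H_s\cdot v-\sum_i\int_{\partial_iN}\partial_\nu u_i\cdot v+O(\|v\|_{C^1}^2),
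\]
where $\nu$ points out of $N$. The second and fourth terms are quadratic remainders.

On $N$ we have the identities
\begin{gather*}
\tfrac12|\nabla u|^2=\tfrac12\sum_iV_i+\sum_i\nabla u_i\cdot\nabla w_i-\sum_{i<j}\nabla u_i\cdot\nabla u_j+\tfrac12|\nabla W|^2,\\
2u_i\cdot w_i=|u|^2-1-|w_i|^2.
\end{gather*}
Integrating the second term of the first identity by parts, the contribution of $N$ to $\LL$ is
\[
\int_N\Bigl(\tfrac12\sum_iV_i-\tfrac12\sum_iV_i|w_i|^2-\sum_{i<j}\nabla u_i\cdot\nabla u_j+\tfrac12|\nabla W|^2\Bigr)+\sum_{i,j}\int_{\partial_jN}\partial_\nu u_i\cdot w_i.
\]
The boundary terms with $j=i$ cancel those from $\Sigma^0$.

\smallskip\noindent\emph{Step 2: fill the holes.}
On the disk $\{|z_l|\ge1\}$, with $l\ne i$, the function $z_i=a_{il}+c_{il}/(z_l-a_{li})$ is smooth in $1/z_l$, and $dz_i$ is divisible by $c_{il}$. So integrals over this disk of $V_i$ times a smooth function, or of $\nabla u_i\cdot\nabla u_j$ with $j\ne l$, are quadratic remainders. So is $\int_{\partial_lN}\partial_\nu u_i$, by the divergence theorem on the disk.

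It follows that the terms $\frac12\int V_i$ and the area of $F_s|_{\Sigma^0}$ add up to $\Area(F_s)$, modulo remainders. On $\partial_jN$, the function $w_i-w_{ij}$ is a constant plus a term of first order in $y$, so we may replace $w_i$ by $w_{ij}$ there. Each pair $i<j$ is left with the term
\[
\Pi_{ij}=\int_{\partial_jN}\partial_\nu u_i\cdot w_{ij}+\int_{\partial_iN}\partial_\nu u_j\cdot w_{ji}-\int_{N_{ij}}\nabla u_i\cdot\nabla u_j,
\]
where $N_{ij}=\{|z_i|<1,\ |z_j|<1\}$.

\smallskip\noindent\emph{Step 3: compute a residue.}
Integration by parts gives
\[
\Pi_{ij}=-\int_{N_{ij}}V_i\,u_i\cdot w_{ij}-\int_{\partial_iN}(w_{ij}\cdot\partial_\nu w_{ji}-w_{ji}\cdot\partial_\nu w_{ij}).
\]
Write $w_{ij}=\ell+R_{ij}$, where $\ell=2\Ree(c_{ij}\partial u_j(a_{ji})/x_{ij})$ is harmonic away from $x_{ij}=0$. Green's formula on the punctured disk $\{|z_i|<1,\ x_{ij}\ne0\}$ gives
\[
\int_{\partial_iN}(\ell\cdot\partial_\nu w_{ji}-w_{ji}\cdot\partial_\nu\ell)=-\int_{|z_i|<1}V_i\,u_i\cdot\ell+8\pi\Ree\bigl(c_{ij}\,\partial u_i(a_{ij})\cdot\partial u_j(a_{ji})\bigr).
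\]
The integral of $V_i\,u_i\cdot\ell$ over $\{|z_j|\ge1\}$ is a remainder, since $\ell$ has an integrable simple pole in the coordinate $1/z_j$. The boundary terms involving $R_{ij}$ are remainders too. Hence
\[
\Pi_{ij}\equiv-8\pi\Ree\bigl(c_{ij}\,\partial u_i(a_{ij})\cdot\partial u_j(a_{ji})\bigr)-\int_NV_i\,u_i\cdot R_{ij},
\]
which proves \eqref{eq:area}.

At the actual surface, \eqref{eq:logx} and \eqref{eq:sizes} show that $\qq$, $|\nabla W|^2$ and $\mathcal S$ are $O(t^{2-})$. The $\hat g$-area of $N$ is $O(L)$, so the bound for $\Psi$ follows from \eqref{eq:areaS}.
\end{proof}

\section{The gluing obstruction}

We construct a variation of $(p,v,W)$ under which each term of \eqref{eq:area} is almost homogeneous of degree two, and compute the defect.

\subsection{The tree of scales}

In the coordinate $z=z_1$, a neck is the unit disk with holes of radius $(1+o(1))|c_j|$ around the points $a_j$. The holes have disjoint collars $\{1/2<|z_j|<1\}$. So the distance between two of them is comparable to $|a_j-a_l|\gtrsim|c_j|$. By \eqref{eq:logx}, we may assume that the finite limits
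\[
\gamma_{jl}=\lim\log_t|a_j-a_l|\quad(j\ne l),\qquad \gamma_{jj}=\lim\log_t|c_j|
\]
exist. They satisfy $0\le\gamma_{jl}\le\gamma_{jj}$ and $\gamma_{jj}\ge1$. List them, together with $0$, as $0=h_0<h_1<\cdots$.

An \emph{edge} $e$ consists of a level $h_{b+1}$ and an equivalence class of the relation $\gamma_{jl}\ge h_{b+1}$ on $\{j:\gamma_{jj}\ge h_{b+1}\}$. Write $j\in e$ if $j$ belongs to this class, and fix one of the corresponding points $a_j$ as the centre $a_e$. Put
\[
\ell_e=h_{b+1}-h_b,\qquad r_e=t^{(h_b+h_{b+1})/2}.
\]
The holes with $j\in e$ lie within $t^{h_{b+1}-o(1)}$ of $a_e$. All other boundary circles are at distance at least $t^{h_b+o(1)}$. In polar coordinates $(r,\theta)$ about $a_e$, the annuli
\[
A_e=\{r_e<r<2r_e\}\ \subset\ A_e^+=\{t^{\ell_e/4}r_e<r<t^{-\ell_e/4}r_e\}
\]
therefore lie in $N$. The components of $N\setminus\bigcup A_e$ are the vertices of a tree with these edges. Any two ends are separated by at least one $A_e$.

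Let $\chi_e$ be a fixed decreasing cutoff function of $r/r_e$, equal to $1$ for $r\le r_e$ and to $0$ for $r\ge2r_e$. For a two-form $\phi$, put
\[
\langle\phi\rangle_e=\int_{A_e}(-r\partial_r\chi_e)\,\phi.
\]
Thus $\langle r^{-1}dr\,d\theta\rangle_e=2\pi$. We regard $\qq$ as a two-form.

\subsection{The Euler variation}

We first record the constraint $|u|=1$ in a convenient form. Expanding the square gives, for arbitrary $(p,W)$,
\begin{equation}\label{eq:constraint}
|u|^2-1=2P+2\sum_ju_j\cdot(d_j-d_1)+g_0(p)+2\Bigl(\sum_ju_j-d_1\Bigr)\cdot W^\circ+|W^\circ|^2,
\end{equation}
where $g_0$ is an analytic function of $(s,a_{ij})$. At the actual surface, $g_0=O(t^{1-})$.

Apply Lemma~\ref{lem:euler} at $p$ to the real and imaginary parts of the following definable functions:
\[
\begin{array}{c|c|c|c|c|c}
\text{function}&s,\ a_{ij}&c_j&a_j-a_l&c_{ij},\ d_i-d_1,\ g_0,\ \mu&\Psi\\\hline
\text{weight}&0&\gamma_{jj}&\gamma_{jl}&1&2
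\end{array}
\]
Its hypotheses hold by \eqref{eq:sizes} and Proposition~\ref{prop:area}. We obtain a vector $\xi$, and consider the parameters $p+\varepsilon\xi$. A dot denotes the derivative at $\varepsilon=0$. Each function $g$ of weight $b$ in the table satisfies $\dot g=bg+O(t^{b+})$.

\begin{lemma}\label{lem:Y}
There are bi-Lipschitz maps from $N$ to the varied necks, preserving $z_i$ on the $i$th circle, whose velocity $Y$ satisfies
\begin{align}
DY&=\omega\,\mathrm{Id}+\sum_e\ell_e\,(r\partial_r\chi_e)\,\partial_r\otimes dr+O(t^{0+}),&\omega&=\sum_e\ell_e\chi_e,\label{eq:DY}\\
\frac{Y(z)-\dot a_j}{z-a_j}&=\omega_j(z)+O(t^{0+}),&\omega_j&=\sum_{e\ni j}\ell_e\chi_e.\label{eq:Yj}
\end{align}
\end{lemma}

\begin{proof}
Put $Y_0=\sum_e\ell_e\chi_e(z)(z-a_e)$. If $j\in e$, then $|a_j-a_e|/|z-a_j|=O(t^{0+})$ where $\chi_e\ne1$. If $j\notin e$, then $|z-a_e|/|z-a_j|=O(t^{0+})$ where $\chi_e\ne0$. Hence
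\[
Y_0(z)-Y_0(a_j)=(\omega_j(z)+O(t^{0+}))(z-a_j).
\]
Since $\omega_j(a_l)=\gamma_{jl}$, the numbers $\dot a_j-Y_0(a_j)$ are $O(t^{0+})$, and their differences are $O(t^{0+})|a_j-a_l|$.

A point of the $j$th circle with fixed $z_j$ has velocity
\[
\dot a_j+\frac{\dot c_j}{c_j}(z-a_j)+\frac{\dot a_{j1}}{c_j}(z-a_j)^2,
\]
whereas $Y_0=Y_0(a_j)+\gamma_{jj}(z-a_j)$ there. On the circle $|z|=1$, both the required velocity and $Y_0$ vanish. So the difference between the required velocity and $Y_0$ has Lipschitz constant $O(t^{0+})$ on $\partial N\cup\{a_j\}_j$. Extend it to the plane with a comparable constant and add it to $Y_0$. The maps $z+\varepsilon Y$ need only an $O(\varepsilon^2)$ correction near the boundary.
\end{proof}

From now on, dots on $N$ denote derivatives following these maps. Let $\varrho(z)=\min_j|z-a_j|$, with $\varrho=1$ if there are no holes. A \emph{monomial} is a product of integer powers of $z-a_j$, $c_j$, $a_j-a_l$, their conjugates, and $\varrho$. The derivatives $dz_i/dz$ are monomials up to sign, as are
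\begin{equation}\label{eq:monomials}
x_{1j}=z-a_j,\qquad x_{j1}=\frac{c_j}{z-a_j},\qquad x_{jl}=\frac{c_j(a_l-z)}{(z-a_j)(a_l-a_j)}.
\end{equation}

\begin{lemma}\label{lem:monomial}
If a monomial $\mm$ is $O(t^{b-})$ on $N$, then $\dot\mm=b\,\mm+O(t^{b+})$ on $N$.
\end{lemma}

\begin{proof}
By \eqref{eq:Yj} and the choice of $\xi$, we have $\dot\mm=(\omega_\mm+O(t^{0+}))\mm$. The real function $\omega_\mm$ is constant on each component of $N\setminus\bigcup A_e$, and interpolates across the annuli.

Up to $o(1)$, the function $\log_t|\mm|$ descends to the tree. It is affine along each edge, parametrized by $\log_tr\in[h_b,h_{b+1}]$ in the notation above, and its value at a vertex is the corresponding value of $\omega_\mm$. Indeed, these statements are immediate for each factor of $\mm$. By hypothesis, the vertex values are all at least the exponent $b$ of the lemma.

If both values on an edge equal $b$, then $\omega_\mm=b$ on that edge. If a vertex has value greater than $b$, then $\mm=O(t^{b+})$ on its component and on the adjacent $A_e$, since these annuli lie at the midpoints of the edges. In either case $(\omega_\mm-b)\mm=O(t^{b+})$.
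\end{proof}

Taking $\mm=x_{ij}$ and $b=0$ gives $\dot z_i=O(t^{0+})$. Hence Lemma~\ref{lem:monomial} also holds for a monomial multiplied by a smooth function of $s$, the $a_{ij}$ and the $z_i$.

We vary $W$ by transporting $W^\circ$ and multiplying it by $1+\varepsilon$, so that $\dot W^\circ=W^\circ$. On the $i$th circle, $w_{ij}$ is a smooth function of the parameters which vanishes when $c_{ij}=0$. Thus \eqref{eq:wi} gives $\dot w_i=w_i+O(t^{1+})$ there, in $C^2$. We can therefore vary $v$ so that the matching condition persists and
\[
\dot v=v+O(t^{1+})\quad\text{in }C^1(\Sigma^0).
\]

\begin{proposition}\label{prop:stationary}
This variation satisfies $\dot\LL=O(t^{2+})$.
\end{proposition}

\begin{proof}
The variation field $\varphi=\dot u$ is Lipschitz on $S$, and $\sup|\varphi|=O(t^{0+})$. On $N$, the Dirichlet energy is at least the area, with equality at $\varepsilon=0$. Their first variations therefore agree. Since $|u|=1$,
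\[
\dot\LL=-\int_SH\cdot\varphi\,dA_S+\int(u\cdot\varphi)\,(2\,dA_S-d\mathsf V).
\]
By Proposition~\ref{prop:slice}, $\int|H|\,dA_S\lesssim\sigma L$, so the first term is $O(t^{2+})$.

The measure $2\,dA_S-d\mathsf V$ has total variation $O(t^{1-})$. On $\Sigma^0$ this follows from the bound for $v$. On $N$, its density is $|\nabla u|^2-\sum V_i=O(c+M)$.

It remains to show that $u\cdot\varphi=O(t^{1+})$. The function $P$ is a sum of monomials of modulus $|c_{ij}|$ with smooth coefficients. So each term $g$ on the right of \eqref{eq:constraint} satisfies $\dot g=g+O(t^{1+})$. These terms add up to zero, and their derivatives add up to $2u\cdot\varphi$. On $\Sigma^0$, argue in the same way with $|u|^2-1=2F_s\cdot v+|v|^2$.
\end{proof}

\subsection{The logarithmic terms}

\begin{proposition}\label{prop:defect}
We have $\dot\LL=2(\LL-\Area(\Lambda))+\mathcal D+O(t^{2+})$, where
\[
\mathcal D=\sum_e\ell_e\Bigl\langle\tfrac12\bigl(|W_r|^2-r^{-2}|W_\theta|^2\bigr)\,r\,dr\,d\theta-\qq\Bigr\rangle_e.
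\]
\end{proposition}

\begin{proof}
Differentiate \eqref{eq:area}. By construction, $\dot\Psi=2\Psi+O(t^{2+})$. The variables of $\mathcal S$ satisfy $\dot s,\dot a_{ij}=O(t^{0+})$, $y=O(t^{1-})$ and $\dot y=y+O(t^{1+})$. Taylor's formula gives $\dot{\mathcal S}=2\mathcal S+O(t^{2+})$.

Write $\qq$ as a function times the form $\varrho^{-2}dA(z)$, whose total mass is $O(L)$. By \eqref{eq:DY} and \eqref{eq:Yj}, this form has logarithmic derivative $\sum_e\ell_e\,r\partial_r\chi_e+O(t^{0+})$. By \eqref{eq:monomials}, $\varrho\,|dz_i/dz|\le2|x_{ij}|$ for all $j\ne i$.

Expand $w_i$ by \eqref{eq:wi}. The function is then a sum of three kinds of terms. Each is a smooth coefficient times a monomial of size $O(t^{b})$, times $2-b$ factors $W^\circ+d_i-d_1$, where $b$ is $2$, $1$ or $0$. For example,
\[
\varrho^2|dz_i/dz|^2|x_{ji}||x_{li}|\le4|c_{ij}||c_{il}|.
\]
Lemma~\ref{lem:monomial} therefore gives
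\[
\frac d{d\varepsilon}\int\qq=2\int\qq-\sum_e\ell_e\langle\qq\rangle_e+O(t^{2+}).
\]

Finally, in the Euclidean metric of the $z$-plane,
\[
\frac d{d\varepsilon}\,\frac12\int|\nabla W|^2=\int|\nabla W|^2+\frac12\int\bigl(\operatorname{div}Y\,|\nabla W|^2-2\langle\nabla W,DY\,\nabla W\rangle\bigr).
\]
Insert \eqref{eq:DY}. The conformal part $\omega\,\mathrm{Id}$ contributes nothing, and the error is $O(t^{0+})\int|\nabla W|^2=O(t^{2+})$. The remaining part gives the terms in $W$ in $\mathcal D$.
\end{proof}

\begin{proposition}[Gluing obstruction]\label{prop:positive}
There is $\kappa>0$ such that $\mathcal D\ge\kappa\eta^2-O(t^{2+})$.
\end{proposition}

\begin{proof}
Fix an edge $e$. By \eqref{eq:monomials}, there are two possibilities for a pair of ends on $A_e^+$.
\begin{itemize}
\item If $A_e$ separates $i$ from $j$, then $x_{ij}$ is a constant multiple of $(z-a_e)^{\pm1}$, up to a factor $1+O(t^{0+})$. The same holds on a polynomially larger annulus, where $|x_{ij}|\le2$. Hence $x_{ij}$ and $x_{ji}$ are $O(t^{0+})$ on $A_e^+$, and $r|dz_i/dz|=(1+O(t^{0+}))|x_{ij}|$.
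\item Otherwise, $r|dz_i/dz|=O(t^{0+})|x_{ij}|$.
\end{itemize}
Each end is separated from some other end. In particular, \eqref{eq:logx} gives $|dz_i|_{\hat g}=O(t^{0+})$ on $A_e^+$ for all $i$.

\smallskip\noindent\emph{Step 1: the curvature term.}
The terms of $\qq$ containing $W^\circ+d_i-d_1$ contribute $O(t^{2+})$ to $\langle\qq\rangle_e$. So do those containing $V_iw_{ij}$ or $V_iR_{ij}$ with $i,j$ on the same side. If $j\ne l$ are both separated from $i$, the term $V_i\,w_{ij}\cdot w_{il}$ contributes $o(c^2)$. This is because the tangent planes of the sheets $j$ and $l$ become orthogonal.

Now let $i,j$ be separated, and let $\mathsf e_i>0$ be the Euclidean energy density of $u_i$ at $s=z=0$. To leading order on $A_e$, the form $V_i\,dA_{\hat g}$ is $\mathsf e_i|x_{ij}|^2\,r^{-1}dr\,d\theta$. The angular averages of $|w_{ij}|^2$ and $R_{ij}$ are, to leading order,
\[
\tfrac12\mathsf e_j|x_{ji}|^2\qquad\text{and}\qquad\tfrac14|x_{ji}|^2\Delta u_j=-\tfrac14\mathsf e_j|x_{ji}|^2u_j.
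\]
Moreover $u_i\cdot u_j\to1$. The three terms of $\qq$ belonging to the pair thus have total average $(-\frac14-\frac14+\frac14)\mathsf e_i\mathsf e_j|c_{ij}|^2$. Hence
\begin{equation}\label{eq:dipole}
-\langle\qq\rangle_e=\frac\pi2\sum_{\substack{i<j\\\text{separated by }A_e}}\mathsf e_i\mathsf e_j|c_{ij}|^2+o(c^2)+O(t^{2+}).
\end{equation}

\smallskip\noindent\emph{Step 2: the angular energy.}
On $A_e^+$ we have $\rr\lesssim\sum|dz_i|+M=O(t^{0+})$. So \eqref{eq:Wprime} gives $\Delta W'=O(t^{1+})$ there. Solve $\Delta W''=\mathbf 1_{A_e^+}\Delta W'$ on $N$ with zero boundary values. The metric $\hat g$ has bounded geometry, and its area and diameter are $O(L)$. Its Poincar\'e constant is therefore bounded by a power of $L$, and $\int|\nabla W''|^2=O(t^{2+})$.

The function $W'-W''$ is harmonic on $A_e^+$, with energy $O(t^{2-})$. By Fourier expansion, its angular energy on $A_e$ is $O(t^{2+})$.

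On $A_e$ we also have $r|\nabla P|_{\mathrm{Eucl}}=o(c)$. For separated pairs this follows from orthogonality, and for the others from the second alternative above. Since $\int_{A_e}|\nabla u|^2\to0$, the energy of $Pu$ on $A_e$ is $o(c^2)$. Consequently
\begin{equation}\label{eq:angular}
\langle r^{-2}|W_\theta|^2\,r\,dr\,d\theta\rangle_e=o(c^2)+O(t^{2+}).
\end{equation}

\smallskip\noindent\emph{Step 3: the flux.}
Let $f_e=\langle W_r\,dr\,d\theta\rangle_e$, a weighted average of the fluxes of $W$ through the circles in $A_e$. By Cauchy--Schwarz,
\[
\langle|W_r|^2\,r\,dr\,d\theta\rangle_e\ge|f_e|^2/2\pi.
\]
Every pair of ends is separated by some edge, so \eqref{eq:dipole} and \eqref{eq:angular} give
\[
\mathcal D\ge\kappa\Bigl(c^2+\sum_e|f_e|^2\Bigr)-O(t^{2+}).
\]
It suffices to show that $\eta\lesssim c+\sum|f_e|+\sigma L$.

We may assume $c+\sigma L=o(\eta)$, and take the end $i$ from Proposition~\ref{prop:linear}(2). The component of $N\setminus\bigcup A_e$ containing this end contains no other end. Apply the divergence theorem to $W'$ between the circle $|z_i|=\tau$ and the adjacent annuli $A_e$. The fluxes of $Pu$ are $O(c)$, so \eqref{eq:tight} gives
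\[
\kappa\eta\le\Bigl|\int_{|z_i|=\tau}\partial_\nu W\Bigr|\le\sum_e|f_e|+C\bigl(c+\epsilon(\tau)\eta+\sigma L\bigr).
\]
Choose $\tau$ small and absorb the term $C\epsilon(\tau)\eta$.
\end{proof}

\subsection{The discrete \L{}ojasiewicz estimate}

Combining \eqref{eq:areaS} with Propositions~\ref{prop:stationary}, \ref{prop:defect} and \ref{prop:positive}, we obtain
\[
6m+\kappa\eta^2\le O(t^{2+}).
\]
Since $m\ge0$ and $t^2=\max\{m,\eta^2\}$, this is impossible for large $k$. Thus no sequence as in Section~\ref{sect:necks} satisfies \eqref{eq:hyp}.

\begin{proposition}[Discrete \L{}ojasiewicz estimate]\label{prop:loj}
There are $q\in(1,2)$ and a neighbourhood of $\mathbf C_0$, in the topology of local flat convergence in $B_4$, with the following property. If $T_{0,R}$ is a minimizer without boundary in this neighbourhood and $m(R)\ge0$, then $m(R)^q\le E(R)$.
\end{proposition}

\begin{proof}
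Otherwise there are minimizers $T_k\to\mathbf C_0$ with $m(1)>0$ and $E<m(1)^{2-1/k}$. Since $t^2\ge m\ge m(1)$, they satisfy \eqref{eq:hyp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Let $T_k\to\mathbf C_0$ be minimizing cones with density at least that of $\mathbf C_0$. Then $E=0$ and $m\ge0$, so $t=0$ for large $k$. Hence the densities agree, and the link coincides with $F_s$ outside the disks $\{|z|<1/2\}$. In particular $F_s$ is minimal. Both surfaces are analytic, so the link contains $F_s(\Sigma)$. Any further component would lie in a small ball about a multiple point, which is impossible for a closed minimal surface. The last assertion follows by compactness.
\end{proof}

\section{Uniqueness of the tangent cone}

Let $\mathbf C_0$ be a tangent cone of $T$ at the origin. Then $m\ge0$ and $m(R)\to0$ as $R\to0$. We follow the iteration in \cite{Li}.

\subsection{Summability of radial variation}

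Put $R_j=4^{-j}R_0$ and $m_j=m(2R_j)$, so that $E(R_j)=m_j-m_{j+1}$. Let $\alpha=1-q/2\in(0,1/2)$.

\begin{lemma}\label{lem:sum}
If $m_j\le1$ and \eqref{eq:loj} holds at $R_j$, then $\sqrt{E(R_j)}\le C(m_j^\alpha-m_{j+1}^\alpha)$.
\end{lemma}

\begin{proof}
When $m_{j+1}\le m_j/2$, the left side is at most $m_j^\alpha$, and the assertion is clear. In the other case, \eqref{eq:loj} gives $E(R_j)\ge(m_j/2)^q$. By the mean value theorem,
\[
m_j^\alpha-m_{j+1}^\alpha\ge\alpha\,m_j^{-q/2}E(R_j)\ge C^{-1}\sqrt{E(R_j)}.\qedhere
\]
\end{proof}

\subsection{Proof of tangent-cone uniqueness}

By \eqref{eq:drift}, a subsequence of $T_{0,R}$ with $R\to0$ converges to a cone exactly when the slices $\Gamma_R$ converge to its link. Compactness therefore gives $\delta>0$ such that Proposition~\ref{prop:loj} applies at every small radius with $\mathbf F(\Gamma_R-\Lambda)<\delta$.

Choose $R_0$ along a sequence of scales producing $\mathbf C_0$, so small that $\mathbf F(\Gamma_{R_0}-\Lambda)<\delta/2$ and $Cm_0^\alpha<\delta/2$ for the constant $C$ below. Suppose that $\mathbf F(\Gamma_{R_j}-\Lambda)<\delta$ for all $j<l$. Then \eqref{eq:drift} and Lemma~\ref{lem:sum} give
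\[
\mathbf F(\Gamma_{R_l}-\Gamma_{R_0})\le C\sum_{j<l}\sqrt{E(R_j)}+C\sqrt{m_l}\le Cm_0^\alpha<\delta/2.
\]
By induction, \eqref{eq:loj} holds at every $R_j$. Summing Lemma~\ref{lem:sum} from $j$ onwards shows that $\Gamma_R$ converges as $R\to0$. The limit must be $\Lambda$, and
\[
\mathbf F(\Gamma_R-\Lambda)\le Cm_j^\alpha,\qquad R\le2R_j.
\]
Hence $\mathbf C_0$ is the only tangent cone. Finally, $m_{j+1}^q\le m_j-m_{j+1}$ implies $m_j\le Cj^{-1/(q-1)}$. This gives the rate in Theorem~\ref{thm:main}, with $\beta=\alpha/(q-1)$.\qed

\end{document}
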